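\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^{n}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HT}{\mathcal{H}}
\newcommand{\Lb}{\underline{L}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\veps}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[$L^p$ theory for quasilinear wave equations]{$L^{p}$ regularity and well-posedness for quasilinear wave equations}
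\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that quasilinear wave equations on $\R^{1+n}$ are locally well posed in the Besov versions $\B^{s,p}$ of the Hardy spaces for Fourier integral operators. If $n\geq3$ and $2\leq p\leq\infty$, or if $n=2$ and $p=\infty$, this holds whenever $\B^{s,p}$ embeds into $C^{2}$. For $p=\infty$ the condition reads $s>(n+7)/4$. The data may then have fewer derivatives in $L^{2}$ than the theorem of Smith and Tataru requires, and for $n\geq4$ fewer than the scaling exponent. It follows that the solutions lose only $(n-1)|\frac12-\frac1p|$ derivatives in the $L^p$-based Besov scale, as in the theorem of Seeger, Sogge and Stein, although their metrics are barely better than $C^{1}$.
\end{abstract}

\maketitle

\section{Introduction}

This article extends the sharp fixed-time $L^{p}$ theory of the wave equation to quasilinear equations.

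Linear waves lose $(n-1)|\frac12-\frac1p|$ derivatives in $L^{p}(\Rn)$. This was proved by Peral \cite{Peral} and Miyachi \cite{Miyachi} for constant coefficients, and by Seeger, Sogge and Stein \cite{SSS} for smooth ones. The loss rules out well-posedness in Sobolev spaces over $L^{p}$ for $p\neq2$ (see also \cite{Brenner,Rauch}), and the local theory of quasilinear equations has accordingly been built on $L^{2}$.

Hassell and Rozendaal \cite{HR} showed how to live with this loss for linear equations with $C^{1,1}$ coefficients. They solved such equations in the Hardy spaces for Fourier integral operators from \cite{SmithH,HPR}, on which no derivatives are lost. However, the metric of a classical solution to a quasilinear equation is merely $C^{1}$, a full derivative short of their hypothesis.

We recover this derivative from the fact that the metric itself solves a wave equation. The outcome is a local theory for general quasilinear wave equations in spaces built on $L^{p}$, which reaches down to the threshold for classical solutions.

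\subsection{Setting}

Let $n\geq2$ and $\partial=(\partial_{t},\nabla)$. We consider
\begin{equation}\label{eq:main}
g^{\alpha\beta}(\phi,\partial\phi)\partial_{\alpha}\partial_{\beta}\phi=F(\phi,\partial\phi),\qquad(\phi,\partial_{t}\phi)(0)=(\phi_{0},\phi_{1}).
\end{equation}
The unknown is real and may be vector-valued. The functions $g$ and $F$ are smooth, $F(0,0)=0$, and $(g^{\alpha\beta})$ is symmetric of signature $(-,+,\dots,+)$ with $g^{00}=-1$. No null condition is imposed. After a modification of the coefficients outside a compact set of states, this includes irrotational isentropic compressible flow away from vacuum, and timelike minimal surfaces.

Hughes, Kato and Marsden \cite{HKM} proved that \eqref{eq:main} is well posed in $H^{s}\times H^{s-1}$ whenever $H^{s}\subseteq C^{2}$, that is, for $s>\frac n2+2$. After work of Bahouri and Chemin \cite{BC}, Tataru \cite{Tataru}, and Klainerman and Rodnianski \cite{KR}, Smith and Tataru \cite{ST} lowered this to $s>\frac{11}{4}$ for $n=2$, and to $s>\frac{n+3}{2}$ for $n=3,4,5$. For $n=3$ their result is sharp, by Lindblad's example \cite{Lindblad}. Ai, Ifrim and Tataru \cite{AIT} went further for the minimal surface equation, using its null structure. The scaling exponent is $\frac n2+1$.

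Outside of $L^{2}$, the results known to us concern linear equations with at least $C^{1,1}$ coefficients \cite{HR,LRS,RS26}, linear equations with a product structure \cite{FP}, and semilinear equations \cite{Grunrock,RS23}.

\subsection{Spaces adapted to Fourier integral operators}

Let $P_{\la}$, for $\la\in\{1,2,4,\dots\}$, be a radial Littlewood--Paley decomposition, with symbols supported where $\la/2\leq|\xi|\leq2\la$, or where $|\xi|\leq2$ if $\la=1$. Let $\Theta_{\la}\subseteq S^{n-1}$ be a maximal $\la^{-1/2}$-separated set, and let $P_{\la}=\sum_{\omega\in\Theta_{\la}}P_{\la,\omega}$ be the usual smooth decomposition into sectors of aperture $\eqsim\la^{-1/2}$. We leave $P_{1}$ undivided. For $p\in[2,\infty]$ and $s\in\R$, set $s(p):=\frac{n-1}{2}(\frac12-\frac1p)$ and
\[
\|f\|_{\B^{s,p}}:=\Big\|\big(\la^{s+s(p)}\|P_{\la,\omega}f\|_{L^{p}(\Rn)}\big)_{\la,\omega}\Big\|_{\ell^{p}}.
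\]
On a dyadic annulus this is the norm of the Hardy space $\HT^{s,p}_{FIO}(\Rn)$, so that $\HT^{s+\veps,p}_{FIO}\subseteq\B^{s,p}\subseteq\HT^{s-\veps,p}_{FIO}$ for all $\veps>0$ (see \cite{Roz,RS23}). One has $\B^{s,2}=H^{s}$, and interpolation between $p=2$ and $p=\infty$ gives embeddings involving the classical Besov spaces:
\begin{equation}\label{eq:embed}
B^{s+s(p)}_{p,p}\subseteq\B^{s,p}\subseteq B^{s-s(p)}_{p,p}.
\end{equation}

\subsection{Main results}

Set
\[
s_{*}:=2+s(p)+\tfrac np\quad\text{if }n\geq3,\qquad s_{*}:=2+s(p)+\tfrac np+\tfrac1{2p}\quad\text{if }n=2.
\]

\begin{theorem}\label{thm:main}
Let $p\in[2,\infty]$, $s>s_{*}$ and $R>0$. Then there exist $T,C>0$ with the following properties. If $\|(\phi_{0},\phi_{1})\|_{\B^{s,p}\times\B^{s-1,p}}\leq R$, then \eqref{eq:main} has a unique solution $\phi\in C^{2}_{b}([0,T]\times\Rn)$, and
\[
\sup_{0\leq t\leq T}\|(\phi,\partial_{t}\phi)(t)\|_{\B^{s,p}\times\B^{s-1,p}}\leq C\|(\phi_{0},\phi_{1})\|_{\B^{s,p}\times\B^{s-1,p}}.
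\]
The solution map is continuous from this ball to $C([0,T];\B^{s',p}\times\B^{s'-1,p})$ for all $s'<s$, and also for $s'=s$ if $p<\infty$.
\end{theorem}

Together with \eqref{eq:embed}, this yields a nonlinear form of the theorem of Seeger, Sogge and Stein.

\begin{corollary}\label{cor:Lp}
Let $p\in[2,\infty]$ and $s>s_{*}$. For data in $B^{s+s(p)}_{p,p}\times B^{s+s(p)-1}_{p,p}$, equation \eqref{eq:main} has a local classical solution, with $(\phi,\partial_{t}\phi)$ bounded in $B^{s-s(p)}_{p,p}\times B^{s-s(p)-1}_{p,p}$.
\end{corollary}

The loss of $2s(p)$ derivatives is optimal already for the flat wave equation. If $n\geq3$ or $p=\infty$, then the range of $s$ in Theorem \ref{thm:main} is optimal for classical solutions. Indeed, let $\widehat\varphi\geq0$ be a smooth radial bump on an annulus, and let $(c_{\la})\in\ell^{p}\setminus\ell^{1}$ be positive. Then $\sum_{\la}c_{\la}\la^{-2}\varphi(\la x)$ belongs to $\B^{s_{*},p}$ and has an unbounded Laplacian.

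The gain over the $L^{2}$ theory is largest for $p=\infty$, where $s_{*}=\frac{n+7}{4}$. The space $\B^{s,\infty}$ carries no additional Sobolev regularity. For instance, it contains
\[
\sum_{\la\geq2}\la^{-s-\frac{n-1}{4}}\sum_{\omega\in\Theta_{\la},\,\omega_{n}>1/2}\cos(\la\omega\cdot x),
\]
which is not $H^{s}$ on any open set. Thus Theorem \ref{thm:main} applies to open sets of large data with little more than $\frac94$ derivatives in $L^{2}_{\mathrm{loc}}$ if $n=2$, and $\frac52$ if $n=3$. The corresponding numbers are $\frac{11}{4}$ and $3$ in \cite{ST}, and $\frac{19}{8}$ and $\frac{11}{4}$ for minimal surfaces in \cite{AIT}. For $n\geq4$, the exponent $\frac{n+7}{4}$ lies below scaling.

We deduce Theorem \ref{thm:main} from an a priori bound for systems
\begin{equation}\label{eq:system}
g^{\alpha\beta}(u)\partial_{\alpha}\partial_{\beta}u=\mathcal{N}(u,\partial u).
\end{equation}
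Here $g$ is as before, and $\mathcal{N}$ is a polynomial of degree at most two in $\partial u$, with coefficients smooth in $u$ and with $\mathcal{N}(0,0)=0$. That bound also gives the following.

\begin{theorem}\label{thm:system}
Let $p\in[2,\infty]$ and $s>s_{*}-1$. For data in $\B^{s,p}\times\B^{s-1,p}$, the system \eqref{eq:system} has a $C^{1}$ distributional solution with $(u,\partial_{t}u)\in L^{\infty}([0,T];\B^{s,p}\times\B^{s-1,p})$, where $T>0$ depends on the data only through a bound for their norm.
\end{theorem}

We do not claim uniqueness in Theorem \ref{thm:system}. We also note that for $p=2$ and $n\geq3$ Theorem \ref{thm:main} recovers \cite{HKM}, not \cite{ST}, and that we do not know whether the term $\frac{1}{2p}$ in $s_{*}$ can be removed for $n=2$ and $2<p<\infty$.

\subsection{Overview of the proof}

We rewrite \eqref{eq:system} as a linear paradifferential equation for $u$, with a perturbative source. By interpolation with the energy estimate, it suffices to bound solutions $v$ to the linear equation for $p=\infty$. In that case the norm of $v_{\la}=P_{\la}v$ is a supremum of averages over flat $(n-1)$-dimensional discs of radius $\la^{-1/2}$. We may therefore follow one disc at a time, and we need neither a parametrix nor a foliation.

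We move the disc along a null direction, and differentiate the average of a transversal derivative of $v_{\la}$. On the disc, the eikonal equation fails by $\la^{-1/2}$, whereas only $\la^{-1}$ is affordable. Now, by the wave equation for $g$, the tangential Laplacian of $g$ is a time derivative along the moving disc, up to lower order terms. Inverting this Laplacian produces an explicit deformation of the disc, of height $\la^{-1}$, which removes the defect.

The remaining errors are products $\partial u\,\partial v$. Estimates at a fixed time miss these by half a derivative. We gain it by integrating over time intervals of length $\la^{-1/2}$, on which both factors are superpositions of constant-coefficient waves.

That the equation for the metric improves the regularity of null surfaces is a central idea of \cite{KR,ST}, and wave packets carried by a single null surface were introduced in \cite{ST}. Our formula for the deformation is related to the phase correction of Rodnianski and Tao \cite{RT}. Frequency-dependent time intervals go back to \cite{BC,Tataru}, and the paradifferential calculus to \cite{Bony,Meyer}. The arguments in \cite{KR,ST} control the geometry through energy fluxes of $H^{s}$ solutions, and these are not available for our data. Their role is taken over by the estimates on small discs in Lemma \ref{lem:trace}.

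\subsection{Organization of this article}

Section \ref{sec:spaces} contains the fixed-time estimates. In Section \ref{sec:para} we set up the linear equation and state the main estimate for it, Theorem \ref{thm:linear}. The results above are derived from this estimate in Section \ref{sec:nonlinear}. We treat the bilinear terms in Section \ref{sec:bilinear}, construct the moving discs in Section \ref{sec:discs}, and prove Theorem \ref{thm:linear} in Section \ref{sec:proof}.

\subsection{Notation}

We set $d:=n-1$ and $x=(x',x_{n})$, and $B$ is the open unit ball of $\R^{d}$. The numbers $\la,\mu,\nu\geq1$ are dyadic, and always $\La:=\la^{1/2}$. We write $f_{\la}:=P_{\la}f$ and $f_{\leq\la}:=\sum_{\mu\leq\la}f_{\mu}$. A function \emph{has frequency} $\mu$ if $\lb\xi\rb\eqsim\mu$ on its spatial Fourier support. Finally, $\D v:=(v,\partial_{t}v,\nabla v)$ and $g\cdot\partial^{2}:=g^{\alpha\beta}\partial_{\alpha}\partial_{\beta}$.

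\section{Function spaces}\label{sec:spaces}

In this section we compare the spaces $\B^{s,p}$ with Sobolev spaces on small discs, and we use this comparison to estimate products.

\subsection{Definitions}

For $q\in[2,\infty]$ and $\rho\in\R$, set $X^{\rho}_{q}:=\B^{\rho+s(q)+n/q,q}$. That is,
\[
\|f\|_{X^{\rho}_{q}}=\big\|\big(\la^{\rho+\frac d2+\frac1q}\|P_{\la,\omega}f\|_{L^{q}}\big)_{\la,\omega}\big\|_{\ell^{q}},\qquad\text{and we write }|f|_{q}:=\|f\|_{X^{0}_{q}}.
\]
Smooth bumps adapted to the sectors have uniformly integrable kernels, and the sectors have bounded overlap. Hence $X^{\rho}_{q}$ is a retract of a weighted $\ell^{q}(L^{q})$ space, and linear estimates for $X^{\rho}_{2}=H^{\rho+n/2}$ and $X^{\rho}_{\infty}$ interpolate to $X^{\rho}_{q}$. For the same reasons, linear changes of variables from a compact subset of $GL_{n}(\R)$ act uniformly boundedly on these spaces.

If $f$ has frequency $\mu$, then $\|f\|_{L^{\infty}}\lesssim|f|_{q}$ and $|\nabla f|_{q}\lesssim\mu|f|_{q}$. Moreover, for large $\mu$ one has
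\begin{equation}\label{eq:group}
|e^{it\sqrt{-\Delta}}f|_{q}\lesssim\lb t\rb^{C}|f|_{q},
\end{equation}
since $e^{it(|\xi|-\omega\cdot\xi)}$ is a symbol adapted to the sector around $\omega$, as in \cite{SSS}.

For the rest of the article, fix $p\in[2,\infty]$ and $\sigma>0$, with $\sigma>\frac{1}{2p}$ if $n=2$. The space in Theorem \ref{thm:main} is then $\B^{s,p}=X^{2+\sigma}_{p}$. We can choose $\delta\in(0,1)$ with $1-d/p'<\delta<2\sigma$, and we set
\[
\ka:=\tfrac n2+\delta,\qquad\veps:=\sigma-\tfrac\delta2>0.
\]
For $r>0$ and $\tau\in\R$, let
\[
\|f\|_{r,\tau}:=\sup_{x,E}\|y\mapsto f(x+rEy)\|_{H^{\tau}(B)},
\]
where $x\in\Rn$ and $E:\R^{d}\to\Rn$ is a linear isometry. One obtains an equivalent norm by using a nonzero Schwartz window in place of $B$, or by letting $E$ range over any larger compact set of injective maps. Since $\ka>d/2$, we have
\begin{equation}\label{eq:algebra}
\|fh\|_{r,\tau}\lesssim\|f\|_{r,\ka}\|h\|_{r,\tau}\qquad(|\tau|\leq\ka).
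\end{equation}

\subsection{Restriction to discs}

\begin{lemma}\label{lem:trace}
Let $f$ have frequency $\mu$, let $0<r\lesssim\mu^{-1/2}$, and set $M:=\max(1,\mu r)$. Then
\begin{align}
\|f\|_{r,-\ka}&\lesssim M^{-d}|f|_{\infty},\label{eq:traceneg}\\
\|f\|_{r,\tau}&\lesssim M^{\tau+1-\frac n2}|f|_{p}\qquad(\tau\geq\min(0,\ka-2)).\label{eq:tracepos}
\end{align}
\end{lemma}

\begin{proof}
For $M=1$ this is Bernstein's inequality, so suppose that $M=\mu r$. We may consider the disc $(ry,0)$, $y\in B$. Let $\zeta$ be a Schwartz window with compact Fourier support, and let $f^{K}$ be the part of $\zeta(y)f(ry,0)$ with frequencies of length at most $K$. We claim that
\begin{equation}\label{eq:traceK}
\|f^{K}\|_{L^{2}(\R^{d})}\lesssim K^{\frac n2-\frac nq}M^{-\frac{d}{q'}}|f|_{q}\qquad(1\leq K\lesssim M).
\end{equation}
For $q=2$ this is Bernstein's inequality in $x_{n}$. For $q=\infty$, collect the sectors into cones of aperture $\eqsim M^{-1}$. Each cone contains $O((\mu^{1/2}/M)^{d})$ sectors, so its contribution to $f$ is bounded by a multiple of $M^{-d}|f|_{\infty}$. After restriction and multiplication by $\zeta$, the contribution of the cone around $\omega$ has Fourier support within $O(1)$ of the segment $\{t\omega'\mid t\eqsim M\}$. It is relevant for $f^{K}$ only if $|\omega'|\lesssim K/M$, which leaves $O(K^{d})$ cones. If it contains a given frequency, then $\omega$ also lies within $O(M^{-1})$ of a fixed great circle through the poles, which leaves $O(K)$ cones. By Plancherel's theorem, $\|f^{K}\|_{L^{2}}^{2}\lesssim K^{1+d}M^{-2d}|f|_{\infty}^{2}$. Interpolation proves the claim.

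Now multiply \eqref{eq:traceK} by $K^{\tau}$ and sum over dyadic $K\lesssim M$. For $q=\infty$ and $\tau=-\ka$ this gives \eqref{eq:traceneg}. For $q=p$, the sum is $O(M^{\tau+1-n/2-1/p})$ if $\tau+\frac n2-\frac np>0$, and $O(M^{-d/p'}\log(2M))$ otherwise. This implies \eqref{eq:tracepos}, because $\tau+1-\frac n2\geq\min(1-\frac n2,\delta-1)>-d/p'$.
\end{proof}

Since $M\lesssim\mu^{1/2}$, we obtain in particular
\begin{equation}\label{eq:tracej}
\|f_{\mu}\|_{r,\ka-j}\lesssim M^{1-j}\mu^{-\veps}\|f\|_{X^{\sigma}_{p}}\qquad(j\leq2,\ r\lesssim\mu^{-1/2}).
\end{equation}

In the converse direction, fix a radial $\chi\in C^{\infty}_{c}(B)$ with $\chi\geq0$, $\int\chi=1$ and sufficiently small support. Then
\begin{equation}\label{eq:discs}
|f_{\la}|_{\infty}\lesssim\la^{d/2}\sup_{x,E}\Big|\int\chi(y)f_{\la}(x+Ey/\La)\ud y\Big|.
\end{equation}
Indeed, if $E$ has range $\omega^{\perp}$, then the average is given by the Fourier multiplier $\widehat\chi(E^{T}\xi/\La)$. This is at least $\frac12$ on the sectors around $\omega$ at frequencies $\la/2$, $\la$ and $2\la$, and its reciprocal is a symbol adapted to them. The right-hand side of \eqref{eq:discs} is in turn dominated by the same expression with $f$ in place of $f_{\la}$.

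\subsection{Products}

\begin{lemma}\label{lem:mult}
There exists a $C\geq0$ such that, for $q\in[2,\infty]$ and $h$ of frequency $\nu$,
\[
|P_{\la}(mh)|_{q}\lesssim(\la/\nu)^{1/2}\lb\la/\nu\rb^{C}\|m\|_{\nu^{-1/2},\ka}|h|_{q}.
\]
In particular,
\begin{equation}\label{eq:product}
|P_{\la}(f_{\mu}h)|_{q}\lesssim(\la/\nu)^{1/2}\mu^{\frac12+\sigma-\veps}|f_{\mu}|_{p}|h|_{q}\qquad(\la,\mu\lesssim\nu).
\end{equation}
\end{lemma}

\begin{proof}
For $q=2$ it suffices to note that $\|m\|_{L^{\infty}}\lesssim\|m\|_{\nu^{-1/2},\ka}$. For $q=\infty$, \eqref{eq:algebra} and \eqref{eq:traceneg} give $\|mh\|_{\nu^{-1/2},-\ka}\lesssim\nu^{-d/2}\|m\|_{\nu^{-1/2},\ka}|h|_{\infty}$. In \eqref{eq:discs} we pair this with an $L^{1}$-normalized bump of relative radius $(\nu/\la)^{1/2}$. Its $H^{\ka}$ norms on unit balls sum to $O(\lb\la/\nu\rb^{C})$. Now interpolate. The last statement follows from \eqref{eq:tracepos}.
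\end{proof}

A \emph{weight} is a sequence $w(\la)\geq1$ with $w(\la)\leq w(2\la)\leq\sqrt2w(\la)$. We define $X^{\rho,w}_{p}$ by inserting the factor $w(\la)$ in the norm of $X^{\rho}_{p}$. All estimates will be uniform in $w$. Nonconstant weights are needed only for the final assertion in Theorem \ref{thm:main}.

Given $u$ and a smooth function $\Phi$, we set
\[
\Phi_{\ll\nu}:=\Phi(0)+(\Phi(u)-\Phi(0))_{\leq\nu/16},\qquad T_{\Phi}f:=\sum_{\nu}\Phi_{\ll\nu}f_{\nu}.
\]
Note that $\Phi_{\ll\nu}f_{\nu}$ has frequency $\nu$.

\begin{lemma}\label{lem:moser}
With constants depending on $\Phi$ and on a bound for $\|u\|_{X^{1+\sigma}_{p}}$, the following statements hold.
\begin{enumerate}
\item $\|\Phi(u)-\Phi(0)\|_{X^{1+\sigma,w}_{p}}\lesssim\|u\|_{X^{1+\sigma,w}_{p}}$.
\item $|\Phi_{\ll\nu}f_{\nu}|_{q}\lesssim|f_{\nu}|_{q}$ for $q\in[2,\infty]$.
\item $\|\Phi(u)f-T_{\Phi}f\|_{X^{\sigma,w}_{p}}\lesssim\|u\|_{X^{1+\sigma,w}_{p}}\sup_{\mu}\mu^{\sigma-1/2}|f_{\mu}|_{p}$.
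\end{enumerate}
In particular, multiplication by $\Phi(u)$ is bounded on $X^{\sigma}_{p}$.
\end{lemma}

\begin{proof}
Write $\Phi(u)-\Phi(0)=\sum_{\nu}m_{\nu}u_{\nu}$, where $m_{\nu}:=\int_{0}^{1}\Phi'(u_{\leq\nu/2}+\vartheta u_{\nu})\ud\vartheta$. By \eqref{eq:tracej} one has $\|\nabla^{j}u_{\leq\nu}\|_{\nu^{-1/2},\ka}\lesssim\nu^{j}$ for all $j\geq0$. The same bounds hold for $m_{\nu}$, since the algebra $H^{\ka}(B)$ is stable under smooth functions. Applying Lemma \ref{lem:mult} to the terms of $\nabla^{j}(m_{\nu}u_{\nu})$, we find that
\[
|P_{\la}(m_{\nu}u_{\nu})|_{p}\lesssim\min\big((\la/\nu)^{1/2},(\nu/\la)^{k}\big)|u_{\nu}|_{p}
\]
for every $k$. Schur's test proves (1). By (1) and \eqref{eq:tracej} we have $\|\Phi_{\ll\nu}\|_{\nu^{-1/2},\ka}\lesssim1$, which gives (2). Finally, the function in (3) is $\sum_{\nu}(\Phi(u)-\Phi(0))_{\nu}f_{\leq8\nu}$. Here we use \eqref{eq:product}, the inequality $\sum_{\mu\leq8\nu}\mu^{1-\veps}\lesssim\nu$, and (1).
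\end{proof}

\section{The paradifferential equation}\label{sec:para}

In this section we associate a linear operator with a solution to \eqref{eq:system}, and we state our main estimate for that operator.

Let $u\in C^{\infty}([0,T];H^{\infty})$ solve \eqref{eq:system}, where $T\leq1$. By the chain rule, the pair $(u,g(u)-g(0))$ solves a system of the same form. Hence we may suppose that \emph{the entries of $g(u)-g(0)$ are among the components of $u$}. We assume that
\begin{equation}\label{eq:boot}
\|u\|_{L^{\infty}([0,T]\times\Rn)}\leq R_{0},\qquad\sup_{0\leq t\leq T}\|\D u(t)\|_{X^{\sigma}_{p}}\leq\M.
\end{equation}
Implicit constants may depend on $R_{0}$ and $\M$. \emph{Constants denoted by $C_{0}$ may depend on $R_{0}$, but not on $\M$.} We call $\la$ large if it exceeds a constant depending on $R_{0}$ and $\M$. For such $\la$, the values of $g_{\ll\la}$ lie in a compact set of Lorentzian metrics determined by $R_{0}$.

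Write $g\cdot\partial^{2}=-\partial_{t}^{2}+G\cdot\nabla\partial$, and
\[
\mathcal{N}(u,\partial u)=\sum_{i\geq1}\Phi_{i}(u)Q_{i}+\Phi_{0}(u)\cdot\D u,
\]
where the sum is finite and each $Q_{i}$ is a monomial $\partial_{\alpha}u^{k}\partial_{\beta}u^{l}$. For such a monomial, and for $v$ with as many components as $u$, let
\[
\Q_{i}v:=\sum_{\nu}\big(\partial_{\alpha}u^{k}_{\leq\nu}\partial_{\beta}v^{l}_{\nu}+\partial_{\beta}u^{l}_{\leq\nu/2}\partial_{\alpha}v^{k}_{\nu}\big),\qquad\Q_{0}v:=\sum_{\nu}v^{G}_{\nu}\cdot\nabla\partial u_{\leq8\nu}.
\]
Here $v^{G}$ consists of those components which for $v=u$ give $G(u)-G(0)$. Set
\[
\Pp v:=-\partial_{t}^{2}v+T_{G}\cdot\nabla\partial v+\Q_{0}v-\sum_{i\geq1}T_{\Phi_{i}}\Q_{i}v,\qquad\F_{\la}v:=g_{\ll\la}\cdot\partial^{2}v_{\la}.
\]

\begin{definition}\label{def:interaction}
A pair $(\mu,\nu)$ is \emph{relevant for $\la$} if $\mu\lesssim\nu\eqsim\la$ or $\mu\eqsim\nu\gtrsim\la$. An \emph{interaction term} at frequency $\la$ is a finite sum of expressions
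\[
\sum_{(\mu,\nu)\text{ relevant}}\int\Phi_{\ll\la'}(x-\tfrac{z_{0}}{\la})\,\D u_{\mu}(x-\tfrac{z_{1}}{\la})\,\D v_{\nu}(x-\tfrac{z_{2}}{\la})\ud\pi_{\mu\nu}(z).
\]
Here $\la'\eqsim\la$, $\Phi$ is $1$ or one of the $\Phi_{i}$, and the $\pi_{\mu\nu}$ are time-independent measures on $\R^{3n}$ with $\int\lb z\rb^{k}\ud|\pi_{\mu\nu}|\lesssim_{k}1$ for all $k$. We suppress the choice of components of $\D u$ and $\D v$.
\end{definition}

\begin{lemma}\label{lem:source}
The function $\F_{\la}v-P_{\la}\Pp v$ has frequency $\la$ and is an interaction term. Moreover, at each time and for $q\in[2,\infty]$ and $\rho>0$,
\begin{align}
|\F_{\la}v-P_{\la}\Pp v|_{q}&\lesssim\la^{\frac12-\rho}\|\D v\|_{X^{\rho}_{q}},\label{eq:half}\\
\|\Pp u\|_{X^{\sigma,w}_{p}}&\lesssim\|\D u\|_{X^{\sigma,w}_{p}},\label{eq:Pu}\\
\|\F_{\la}u\|_{r,\ka-1}&\lesssim\la^{-\veps}\qquad(\la^{-1}\lesssim r\lesssim\la^{-1/2}).\label{eq:Fdisc}
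\end{align}
\end{lemma}

\begin{proof}
The functions $\nu v_{\nu}$ and $\nu^{-1}\nabla\partial v_{\nu}$ are convolutions of $\D v_{\nu}$ with $L^{1}$-normalized Schwartz functions at scale $\nu^{-1}$. For $\mu\leq8\nu$, the same holds for $\nu^{-1}\nabla\partial u_{\mu}$ and $\D u_{\mu}$. Hence $P_{\la}\Q_{0}v$ and $P_{\la}T_{\Phi_{i}}\Q_{i}v$ are interaction terms. What remains of $\F_{\la}v-P_{\la}\Pp v$ is
\[
\sum_{\nu\eqsim\la}\Big([G_{\ll\la},P_{\la}]\cdot\nabla\partial v_{\nu}+P_{\la}\big((G_{\ll\la}-G_{\ll\nu})\cdot\nabla\partial v_{\nu}\big)\Big).
\]
The second part is treated like $\Q_{0}v$. For the commutator one uses that
\[
G_{\ll\la}(x)-G_{\ll\la}(x-z/\la)=\la^{-1}\int_{0}^{1}z\cdot\nabla G_{\ll\la}(x-\vartheta z/\la)\ud\vartheta.
\]
By \eqref{eq:product}, the $X^{0}_{q}$ norms of these two parts, and of $P_{\la}\Q_{i}v$ for $i\geq0$, are bounded by a multiple of
\[
\sum_{\nu\gtrsim\la}(\la/\nu)^{1/2}\sum_{\mu\lesssim\nu}\mu^{\frac12-\veps}|\D v_{\nu}|_{q}\lesssim\la^{\frac12-\rho}\|\D v\|_{X^{\rho}_{q}}.
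\]
With Lemma \ref{lem:moser} (2), this gives \eqref{eq:half}. Since $\Q_{i}u=Q_{i}$, it also shows that $|P_{\mu}Q_{i}|_{p}\lesssim\mu^{1/2-\sigma}$. Now \eqref{eq:Pu} follows from Lemma \ref{lem:moser} and the identity
\[
\Pp u=\sum_{i\geq1}\big(\Phi_{i}(u)Q_{i}-T_{\Phi_{i}}Q_{i}\big)+\Phi_{0}(u)\cdot\D u.
\]

For \eqref{eq:Fdisc}, let $\nu\gtrsim\la$. Cover a disc of radius $r$ by discs of radius $\min(r,\nu^{-1/2})$. By \eqref{eq:tracepos},
\[
\|\D u_{\nu}\|_{r,0}\lesssim\min(\nu r,\nu^{1/2})^{1-\frac n2}\nu^{-\sigma}\lesssim(\la r)^{1-\frac n2}\nu^{-\sigma}.
\]
Estimate the other two factors of the interaction term in $L^{\infty}$, and apply \eqref{eq:tracepos} and \eqref{eq:Pu} to $P_{\la}\Pp u$. This gives $\|\F_{\la}u\|_{r,0}\lesssim(\la r)^{1-n/2}\la^{-\sigma}$. By Bernstein's inequality, the left-hand side of \eqref{eq:Fdisc} is then $O((\la r)^{\delta}\la^{-\sigma})$.
\end{proof}

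We record one more consequence of \eqref{eq:tracej}. For $r\lesssim\mu^{-1/2}$ one has $\|\nabla g_{\ll\mu}\|_{r,\ka-1}\lesssim1$. Hence every constant matrix $h$ satisfies
\begin{equation}\label{eq:freeze}
\|h-g_{\ll\mu}(x+rE\,\cdot)\|_{H^{\ka}(B)}\lesssim r+|h-g_{\ll\mu}(x)|.
\end{equation}

The following theorem is the core of the article. Sections \ref{sec:bilinear}--\ref{sec:proof} are devoted to its proof.

\begin{theorem}\label{thm:linear}
For each $\rho>0$ there exist $C_{0}$, and $T_{0}=T_{0}(\rho,R_{0},\M)>0$, such that the following holds if $T\leq T_{0}$. Let $v\in C^{\infty}([0,T];H^{\infty})$ satisfy $\Pp v=0$. Then
\[
\|\D v(t)\|_{X^{\rho}_{q}}\leq C_{0}\|\D v(t')\|_{X^{\rho}_{q}}\qquad(0\leq t'\leq t\leq T,\ 2\leq q\leq\infty).
\]
\end{theorem}

As $u$ is smooth, $(\Pp-g(u)\cdot\partial^{2})v$ is controlled in $H^{k}$ by $\|\D v\|_{H^{k}}$, for each $k\geq1$. The Cauchy problem for $\Pp$ is therefore uniquely solvable in $H^{\infty}$, and Duhamel's formula holds.

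\section{Quasilinear equations}\label{sec:nonlinear}

In this section we prove Theorems \ref{thm:main} and \ref{thm:system}, assuming Theorem \ref{thm:linear}. We use the classical fact that $H^{\infty}$ data give rise to a unique smooth solution, which persists as long as $\|\D u\|_{L^{\infty}}$, respectively the $C^{2}$ norm of $\phi$, remains bounded (see \cite[Section 6.4]{Hormander} and \cite{ST}).

\begin{proposition}\label{prop:apriori}
For each $R>0$ there exist $T,C>0$ such that the following holds. If the data for \eqref{eq:system} are in $H^{\infty}$ and $\|\D u(0)\|_{X^{\sigma}_{p}}\leq R$, then the smooth solution exists on $[0,T]$, and for every weight $w$ one has
\[
\sup_{0\leq t\leq T}\|\D u(t)\|_{X^{\sigma,w}_{p}}\leq C\|\D u(0)\|_{X^{\sigma,w}_{p}}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:moser}, we may adjoin $g(u)-g(0)$ to $u$ at the cost of increasing $R$. Choose $R_{0}=R_{0}(R)$ with $\|u(0)\|_{L^{\infty}}\leq R_{0}-1$. Suppose that the second bound in \eqref{eq:boot} holds on $[0,T']$, where $T'\leq T$. If $T$ is small in terms of $\M$, then the first bound holds as well.

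Apply Theorem \ref{thm:linear} with $q=p$, for $\rho=\sigma/2$ and for $\rho=\sigma+1$. It shows that the part of the solution operator for $\Pp$ which maps frequency $\nu$ to frequency $\la$ has norm at most $C_{0}\min((\nu/\la)^{\sigma/2},(\nu/\la)^{\sigma+1})$ with respect to $|\D v|_{p}$. By Schur's test, the solution operator is bounded with respect to $\|\D v\|_{X^{\sigma,w}_{p}}$, by a constant $C_{0}\geq1$ independent of $w$. Duhamel's formula and \eqref{eq:Pu} yield
\[
\sup_{t\leq T'}\|\D u(t)\|_{X^{\sigma,w}_{p}}\leq C_{0}\|\D u(0)\|_{X^{\sigma,w}_{p}}+C(\M)T\sup_{t\leq T'}\|\D u(t)\|_{X^{\sigma,w}_{p}}.
\]
Take $\M:=4C_{0}R$, and $T$ so small that $C(\M)T\leq\frac12$. For $w=1$ we recover \eqref{eq:boot} with $\M/2$ in place of $\M$. A continuity argument concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:system}]
Replace each datum $f$ by $\zeta(2^{-j}x)f_{\leq2^{j}}$, where $\zeta(0)=1$ and $\widehat\zeta\in C^{\infty}_{c}(\Rn)$. These functions belong to $H^{\infty}$ and converge to $f$ as distributions. By Lemma \ref{lem:mult}, the approximation is uniformly bounded on the spaces involved, weighted or not.

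Proposition \ref{prop:apriori} provides solutions $u^{j}$ on a common interval, with $\D u^{j}$ uniformly bounded in $X^{\sigma}_{p}\subseteq B^{\sigma}_{\infty,\infty}$. By the equation, $\partial_{t}\D u^{j}$ is bounded in $B^{-1}_{\infty,\infty}$. Hence the $\D u^{j}$ are uniformly H\"older continuous in $(t,x)$, and a subsequence of $(u^{j})$ converges locally in $C^{1}$. The limit solves \eqref{eq:system}, written in divergence form. It inherits the bounds in Proposition \ref{prop:apriori}, by Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For a smooth solution $\phi$, differentiation of \eqref{eq:main} shows that $u:=(\phi,\partial\phi)$ solves a system of the form \eqref{eq:system}. Expressing $\partial_{t}^{2}\phi(0)$ through \eqref{eq:main} and using Lemma \ref{lem:moser}, we obtain
\[
\|\D u(0)\|_{X^{\sigma,w}_{p}}\leq C(R)\|(\phi_{0},\phi_{1})\|_{X^{2+\sigma,w}_{p}\times X^{1+\sigma,w}_{p}}.
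\]
The previous approximation now yields a solution $\phi\in C^{2}_{b}$ which satisfies the stated bound, as well as its weighted versions.

The difference of two $C^{2}_{b}$ solutions solves a linear wave equation with a Lipschitz metric and bounded lower order coefficients. So the energy inequality on cones gives
\[
\|\D(\phi-\tilde\phi)(t)\|_{L^{2}(B(x,1))}\lesssim\|\D(\phi-\tilde\phi)(0)\|_{L^{2}(B(x,C))}\qquad(x\in\Rn),
\]
which proves uniqueness. Taking the $L^{p}$ norm in $x$ and using Bernstein's inequality, we also find that $\|\D(\phi-\tilde\phi)(t)\|_{\B^{-n,p}}\lesssim\|\D(\phi-\tilde\phi)(0)\|_{L^{p}}$. In addition, $\partial_{t}\D\phi$ is bounded in $\B^{s-2,p}$. Interpolation with the uniform bound proves continuity in the data and in time, for all $s'<s$.

If $p<\infty$, then a convergent sequence of data is bounded in $X^{2+\sigma,w}_{p}\times X^{1+\sigma,w}_{p}$ for some weight with $w(\la)\to\infty$. The same then holds for the solutions, uniformly in time. Their high frequencies are thus uniformly small in $\B^{s,p}\times\B^{s-1,p}$, and the case $s'=s$ follows.
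\end{proof}

\section{Bilinear estimates on null planes}\label{sec:bilinear}

In this section we show that integration over a null plane removes the factor $\la^{1/2}$ from \eqref{eq:half}. For a function $m(t,y)$ on $I\times B$, where $I$ is an interval, set
\[
\|m\|_{\A}:=\sup_{t\in I}\big(\|m(t)\|_{H^{\ka+1}(B)}+\La^{-1}\|\partial_{t}m(t)\|_{H^{\ka}(B)}\big).
\]
Bounds in this norm are preserved under products and under composition with smooth functions.

\subsection{Free waves}

A \emph{free wave of frequency $\mu$}, for large $\mu$, is a solution to $\partial_{t}^{2}a=\Delta a$ whose data have frequency $\mu$. We write
\[
[a]_{q}:=\sup_{|t|\leq1}\big(|a(t)|_{q}+\mu^{-1}|\partial_{t}a(t)|_{q}\big).
\]

\begin{lemma}\label{lem:lowhigh}
Let $a$ and $b$ be free waves of frequencies $\mu$ and $\la$, where $\La\leq\mu\leq c_{0}\la$ for a sufficiently small $c_{0}>0$. Let $I\subseteq[-1,1]$ be an interval with $|I|\leq\La^{-1}$. Then
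\[
\Big|\int_{I}\int\chi(y)m(t,y)(ab)(t,y/\La,t)\ud y\ud t\Big|\lesssim\La^{-1-d}\mu^{\delta/2}\|m\|_{\A}[a]_{p}[b]_{\infty}.
\]
\end{lemma}

\begin{proof}
Normalize the three norms on the right, and set $M:=\mu/\La$. Let $\|\cdot\|'_{\tau}$ be the norm $\|\cdot\|_{1/\La,\tau}$, with the supremum restricted to discs in the planes $x_{n}=\text{const}$. Primes on differential operators refer to $x'$. Write
\[
a=a_{0}+\Delta'A,
\]
where $a_{0}$ is a smooth truncation of $a$ to $|\xi'|\lesssim\La$, and $A$ is a free wave with Fourier support in $|\xi'|\gtrsim\La$. By \eqref{eq:traceneg} one has $\|\partial^{j}b\|'_{-\ka}\lesssim\la^{j}\La^{-d}$. Since $\|a_{0}\|'_{\ka}\lesssim\|a\|_{L^{\infty}}\lesssim1$, the contribution of $a_{0}$ is acceptable.

After rescaling, the map $a\mapsto\la A$ is a Fourier multiplier of order $-2$ in $y$. Hence \eqref{eq:tracepos} gives
\[
\|\partial^{j}A\|'_{\ka}\lesssim\la^{-1}\|\partial^{j}a\|'_{\ka-2}\lesssim\la^{-1}\mu^{j}M^{\delta-1}=\La^{-1}\mu^{j-1}M^{\delta}.
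\]
By \eqref{eq:algebra}, it follows that
\begin{equation}\label{eq:pieces}
\|\partial A\,\partial b\|'_{-\ka}+\|b\,\partial^{2}A\|'_{-\ka}\lesssim\La^{1-d}M^{\delta}.
\end{equation}

Set $L:=\partial_{t}+\partial_{n}$ and $\Lb:=\partial_{t}-\partial_{n}$, so that $L\Lb=\Delta'$ on free waves. Then
\[
L(\Lb A\,\Lb b)=\Delta'A\,\Lb b+\Lb A\,\Delta'b=\Lb(b\Delta'A)+\operatorname{div}'(\Lb A\,\nabla'b-b\nabla'\Lb A).
\]
Since $\Lb=L-2\partial_{n}$, this says that
\begin{equation}\label{eq:flux}
2\partial_{n}(b\Delta'A)=L(b\Delta'A-\Lb A\,\Lb b)+\operatorname{div}'(\Lb A\,\nabla'b-b\nabla'\Lb A).
\end{equation}
For small $c_{0}$, the product $b\Delta'A$ has frequency $\la$. It is therefore a spatial convolution of $\la^{-1}\nabla(b\Delta'A)$ with a kernel of bounded $L^{1}$ norm. By \eqref{eq:flux},
\[
b\Delta'A=\la^{-1}(LZ_{0}+\operatorname{div}'Z_{1}),
\]
where $Z_{0}$ and $Z_{1}$ obey the bound in \eqref{eq:pieces}. On the plane of integration, $L$ acts as $\partial_{t}$ and $\nabla'$ acts as $\La\nabla_{y}$. Integrate by parts. The derivatives which land on $\chi m$ are $O(\La)$ in $H^{\ka}$. Including the terms at the endpoints of $I$, we arrive at the bound $\la^{-1}(\La|I|+1)\La^{1-d}M^{\delta}$. It remains to note that $M\leq\mu^{1/2}$.
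\end{proof}

\begin{lemma}\label{lem:nulltrace}
Each free wave $a$ of frequency $\mu$ satisfies, for $q\in[2,\infty]$,
\[
\mu^{n/2}\int_{|(t,x')|\lesssim\mu^{-1/2}}|a(t,x',t)|^{2}\ud x'\ud t\lesssim\mu^{-d/2}(\log\mu)^{2}[a]_{q}^{2}.
\]
\end{lemma}

\begin{proof}
For $q=2$ use Bernstein's inequality in $x_{n}$. By interpolation and complex conjugation, we may suppose that $q=\infty$, $[a]_{\infty}=1$ and $a(t)=e^{-it\sqrt{-\Delta}}a(0)$.

Divide the sectors into $O(\log\mu)$ groups, according to the dyadic size $\alpha\geq\mu^{-1/2}$ of their angle with the positive $\xi_{n}$ axis. A group has $O(\alpha^{d}\mu^{d/2})$ members, and each contributes $O(\lb t\rb^{C}\mu^{-d/2})$ to $a$, by \eqref{eq:group}. Restrict to $x_{n}=t$, and multiply by $\zeta(\mu^{1/2}(t,x'))$ for a positive Schwartz function $\zeta$ with compact Fourier support. The contribution of a sector then has Fourier support within $O(\mu^{1/2})$ of the image of that sector under $\xi\mapsto(\xi_{n}-|\xi|,\xi')$.

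Within a group, these sets have multiplicity $O(\alpha^{-1})$. This is trivial for $\alpha\eqsim\mu^{-1/2}$. For larger $\alpha$ one has $\partial_{\xi_{n}}(\xi_{n}-|\xi|)\eqsim\alpha^{2}$. So the points which are mapped to within $O(\mu^{1/2})$ of a given point lie in a tube parallel to the $\xi_{n}$ axis, of radius $O(\mu^{1/2})$ and length $O(\alpha^{-2}\mu^{1/2})$. This tube makes an angle $O(\alpha)$ with the radial direction, so it meets $O(\alpha^{-1})$ sectors.

By Plancherel's theorem, the left-hand side for a single group is bounded by a multiple of $\alpha^{-1}\alpha^{d}\mu^{d/2}\mu^{-d}\lesssim\mu^{-d/2}$. The triangle inequality completes the proof.
\end{proof}

\subsection{Waves on the rough background}

From here on, $v$ is as in Theorem \ref{thm:linear}, normalized such that
\begin{equation}\label{eq:vnorm}
\sup_{0\leq t\leq T}\|\D v(t)\|_{X^{\rho}_{\infty}}=1.
\end{equation}

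Let $h$ be a constant metric as in \eqref{eq:main}, and let $e_{1},\dots,e_{d}$ be a basis of a spatial hyperplane. There exist two vectors $L$ and $\Lb$ with time component $1$, and a positive definite matrix $c$, such that
\begin{equation}\label{eq:frame}
h=c^{ij}e_{i}\otimes e_{j}-L\odot\Lb,
\end{equation}
where $L\odot\Lb:=\frac12(L\otimes\Lb+\Lb\otimes L)$. They are unique up to an interchange of $L$ and $\Lb$, and they depend smoothly on $h$ and the $e_{i}$. To see this, note that a substitution $x\mapsto Sx+tb$ turns $h$ into the Minkowski metric and the hyperplane into $\{x_{n}=0\}$, after which $L$ and $\Lb$ are $\partial_{t}\pm\partial_{n}$.

Through this substitution, the notion of a free wave and Lemmas \ref{lem:lowhigh} and \ref{lem:nulltrace} carry over to $h$ and to any null plane
\begin{equation}\label{eq:plane}
\iota_{0}(t,x')=(t_{1},x_{1})+(t-t_{1})L+x'_{i}e_{i}.
\end{equation}
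All metrics and frames below range over compact sets, so that the constants are uniform.

\begin{lemma}\label{lem:local}
Let $\mu$ be large, $J\subseteq[0,T]$ an interval and $\ell\gtrsim1$. Suppose that $|h-g(u(t,x_{1}))|\leq\ell\mu^{-1/2}$ for $t\in J$. Then, for $t\in J$, each component of $\D v_{\mu}$ is a finite sum of terms
\[
\tilde\zeta(\mu^{1/2}(x-x_{1}))\int_{J}\mathbf{1}_{\{t\geq t'\}}\,a_{t'}(t,x)\ud\pi(t').
\]
Here $\tilde\zeta$ is a fixed smooth function, $\pi$ is a positive measure, the $a_{t'}$ are free waves for $h$ of frequency $\mu$, and
\[
\int_{J}[a_{t'}]_{\infty}\ud\pi(t')\lesssim(1+\ell\mu^{1/2}|J|)\mu^{-\rho}.
\]
The same holds for $\D u_{\mu}$, with $[a_{t'}]_{p}$ and $\sigma$ in place of $[a_{t'}]_{\infty}$ and $\rho$.
\end{lemma}

\begin{proof}
Let $\zeta_{\mu}:=\zeta(\mu^{1/2}(x-x_{1}))$, where $\zeta$ is a positive Schwartz function with compact Fourier support. Then
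\[
h\cdot\partial^{2}(\zeta_{\mu}v_{\mu})=\zeta_{\mu}\F_{\mu}v+\zeta_{\mu}(h-g_{\ll\mu})\cdot\partial^{2}v_{\mu}+[h\cdot\partial^{2},\zeta_{\mu}]v_{\mu}.
\]
The right-hand side has frequency $\mu$, and its middle term does not involve $\partial_{t}^{2}v_{\mu}$. By \eqref{eq:freeze}, $\|\zeta_{\mu}(h-g_{\ll\mu})\|_{\mu^{-1/2},\ka}\lesssim\ell\mu^{-1/2}$. Hence Lemma \ref{lem:mult} and \eqref{eq:half} show that the right-hand side is $O(\ell\mu^{1/2-\rho})$ in $X^{0}_{\infty}$. Apply Duhamel's formula to $\zeta_{\mu}v_{\mu}$, starting from the left endpoint of $J$, and then divide by $\zeta_{\mu}$ and differentiate. For $u$, one argues in $X^{0}_{p}$ and uses \eqref{eq:Pu} in addition.
\end{proof}

\begin{proposition}\label{prop:bilinear}
Let $\la$ be large, and let $I\subseteq[0,T]$ be an interval containing $t_{1}$ with $|I|\leq\La^{-1}$. Suppose that $|h-g(u(t_{1},x_{1}))|\lesssim\La^{-1}$, and let $\iota_{0}$ be as in \eqref{eq:plane}. Let $(\mu,\nu)$ be relevant for $\la$, and let $a$ and $b$ be components of $\D u_{\mu}(t,x-z_{1}/\la)$ and $\D v_{\nu}(t,x-z_{2}/\la)$. Then
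\[
\Big|\int_{I}\int\chi\,m\,(ab)(\iota_{0}(t,y/\La))\ud y\ud t\Big|\lesssim\lb z_{1}\rb\lb z_{2}\rb\,\La^{-1-d}\la^{-\rho}\mu^{-\veps}\|m\|_{\A}.
\]
\end{proposition}

\begin{proof}
If $\mu\leq\La$, then $\nu\eqsim\la$. In this case $\|a\|_{1/\La,\ka}\lesssim\mu^{-\veps}$ and $\|b\|_{1/\La,-\ka}\lesssim\La^{-d}\la^{-\rho}$, and \eqref{eq:algebra} suffices.

Suppose that $\La<\mu\leq c_{0}\la$, with $c_{0}$ small. Apply Lemma \ref{lem:local} to both factors, with $J=I$, centers $x_{1}-z_{k}/\la$ and $\ell\eqsim\lb z_{k}\rb$. On the plane, the smooth factors from that lemma are bounded in $\A$. The indicator functions merely shorten $I$. So the estimate follows from Lemma \ref{lem:lowhigh}, since $\mu^{\delta/2-\sigma}=\mu^{-\veps}$.

Finally, suppose that $\mu>c_{0}\la$, so that $\mu\eqsim\nu\gtrsim\la$. The hypothesis of Lemma \ref{lem:local} holds along the translated domain of integration, with $\ell\eqsim\lb z_{1}\rb(\mu/\la)^{1/2}$. Cover this domain by $O(\ell(\mu/\la)^{n/2})$ pieces of diameter $O(\mu^{-1/2})$ and duration $\ell^{-1}\mu^{-1/2}$. On each piece, use Lemmas \ref{lem:local} and \ref{lem:nulltrace} and Minkowski's inequality. This gives
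\begin{align*}
\int_{I}\int_{B}|a(\iota_{0}(t,y/\La))|^{2}\ud y\ud t&\lesssim\La^{d}\,\ell\,(\mu/\la)^{n/2}\mu^{-n/2}\mu^{-d/2-2\sigma}(\log\mu)^{2}\\
&\lesssim\lb z_{1}\rb\La^{-1-d}\mu^{-2\sigma}(\log\mu)^{2},
\end{align*}
where we used that $d\geq1$. The same bound holds for $b$, with $z_{2}$ and $\rho$. The Cauchy--Schwarz inequality concludes the proof, as $\mu^{-\sigma-\rho}(\log\mu)^{2}\lesssim\la^{-\rho}\mu^{-\veps}$.
\end{proof}

\section{The moving discs}\label{sec:discs}

In this section we construct a family of discs which is characteristic for $g_{\ll\la}$ up to an error of size $\la^{-1}$.

Fix a large $\mu_{0}$, and let $\La\geq\mu_{0}$. Fix also $t_{0}\in[0,T]$, $x_{0}\in\Rn$, and a hyperplane through $x_{0}$. After a rotation, it is parallel to $\{x_{n}=0\}$. For a function $W$ of $x'\in\R^{d}$ we write
\[
\overline{W}:=\int\chi(y)W(y/\La)\ud y,\quad\Pi W:=\overline{W}+\overline{\nabla'W}\cdot x',\quad\|W\|_{(\tau)}:=\|W(\cdot/\La)\|_{H^{\tau}(B)}.
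\]
Note that $\Pi$ is a projection onto the affine functions.

\subsection{The ray}

Let $N$ be the spatial unit vector in the $x_{n}$ direction. Given $\gamma(t)\in\Rn$ and $\eta(t)\in\R^{d}$, set
\[
\iota(t,x'):=\big(t,\gamma(t)+(x',\eta(t)\cdot x')\big),\quad h(t):=\overline{g_{\ll\la}\circ\iota},\quad k:=g_{\ll\la}\circ\iota-h.
\]
Let $e_{i}(t):=\partial_{x_{i}}\iota$, and decompose $h(t)$ as in \eqref{eq:frame}, with either of the two choices of $L$. Let $\xi(t)$ be the covector which annihilates $L$ and the $e_{i}$, normalized by $\xi(N)=1$. Then $\xi(\Lb)\neq0$, and we define a linear functional on symmetric matrices by
\[
\theta(t)[S]:=-S^{\alpha\beta}\xi_{\alpha}\xi_{\beta}/\xi(\Lb).
\]
We determine $\gamma$ and $\eta$ by the ordinary differential equations
\begin{equation}\label{eq:ray}
(1,\dot\gamma)=L,\qquad\dot\eta=\theta\big[\,\overline{\nabla'k}\,\big],\qquad\gamma(t_{0})=x_{0},\quad\eta(t_{0})=0.
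\end{equation}
The right-hand sides are smooth in $(t,\gamma,\eta)$, and they are $O(1)$ while $|\eta|\leq1$. So, if $T$ is small in terms of $\M$, there is a solution on $[0,t_{0}]$ with $|\eta|\leq1$.

Since $g_{\ll\la}$ is uniformly Lipschitz, $h$, $e_{i}$, $c$, $L$, $\Lb$ and $\theta$ have bounded time derivatives. Moving the derivative in $\overline{\nabla'k}$ onto $\chi$, we see that $|\ddot\eta|\lesssim\La$. Moreover, by \eqref{eq:freeze},
\begin{equation}\label{eq:k}
\|\La k\|_{(\ka)}\lesssim1.
\end{equation}

\subsection{The deformation}

Write $\Delta_{c}:=c^{ij}(t)\partial_{i}\partial_{j}$ on $\R^{d}$, and $Yf:=Y^{\alpha}\partial_{\alpha}f$ for a vector $Y$.

\begin{proposition}\label{prop:psi}
There exists a smooth real-valued function $\psi(t,x')$ such that, with $\beta:=\dot\eta\cdot x'+\partial_{t}\psi$ and uniformly in $t\in[0,t_{0}]$,
\begin{gather}
\|\la\psi\|_{(\ka+1)}\lesssim\mu_{0}^{-\veps/2},\label{eq:psi1}\\
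\|\la(\beta-\theta[k])\|_{(\ka)}+\big\|\Delta_{c}\psi-\theta[(\Lb g_{\ll\la})\circ\iota]\big\|_{(\ka)}\lesssim_{\mu_{0}}1.\label{eq:psi2}
\end{gather}
In particular, $\|\La\beta\|_{(\ka)}+\|\la\psi(t,y/\La)\|_{\A}\lesssim_{\mu_{0}}1$.
\end{proposition}

\begin{proof}
Set $g_{\mu}:=(g(u)-g(0))_{\mu}$, whose entries are components of $u_{\mu}$, and
\[
W_{\mu}:=g_{\mu}\circ\iota,\qquad H_{\mu}:=(\Lb g_{\mu})\circ\iota.
\]
In the first two steps we let $\mu_{0}<\mu\leq\la/16$.

\subsubsection*{The equation on the moving plane}
By \eqref{eq:ray}, $\partial_{t}\iota=L+(\dot\eta\cdot x')N$. Together with \eqref{eq:frame}, this yields
\begin{equation}\label{eq:key}
\Delta_{c}W_{\mu}=\partial_{t}H_{\mu}+\mathcal{R}_{\mu},
\end{equation}
where
\[
\mathcal{R}_{\mu}:=\big(g_{\ll\mu}\cdot\partial^{2}g_{\mu}+(h-g_{\ll\mu})\cdot\partial^{2}g_{\mu}-\dot{\Lb}g_{\mu}\big)\circ\iota-(\dot\eta\cdot x')(N\Lb g_{\mu})\circ\iota.
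\]
All these functions have Fourier support in $|\xi'|\lesssim\mu$.

Say that a function $Z$ on $\R^{d}$ with such Fourier support is \emph{of class $\tau$} if
\[
\|Z(r(y_{0}+\cdot))\|_{H^{\tau}(B)}\lesssim\lb y_{0}\rb\mu^{-\veps}\quad\text{for all }y_{0}\in\R^{d}\text{ and }\mu^{-1}+\La^{-1}\lesssim r\lesssim\mu^{-1/2}.
\]
By \eqref{eq:tracej}, $H_{\mu}$ is of class $\ka-1$. We claim that $\mathcal{R}_{\mu}$ is of class $\ka-2$. For its first and third terms this follows from \eqref{eq:Fdisc} and \eqref{eq:tracej}. The other two are products of $(\nabla\partial g_{\mu})\circ\iota$ with $h-g_{\ll\mu}\circ\iota$ or with $\dot\eta\cdot x'$. On the disc of radius $r$ around $ry_{0}$, the latter factors are $O(r\lb y_{0}\rb)$ in $H^{\ka}$, by \eqref{eq:freeze} and because $|h-g_{\ll\mu}(t,\gamma)|\lesssim\La^{-1}+\mu^{-1}$. On the other hand, \eqref{eq:tracej} with $j=2$ gives
\[
\|\nabla\partial g_{\mu}\|_{r,\ka-2}\lesssim\mu(\mu r)^{-1}\mu^{-\veps}=r^{-1}\mu^{-\veps}.
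\]
Since $|\ka-2|\leq\ka$, the claim follows from \eqref{eq:algebra}.

\subsubsection*{Inverting the Laplacian}
Let $P'_{\nu}$ be the Littlewood--Paley projections on $\R^{d}$, and set
\[
S_{\mu}:=\sum_{\nu\leq\mu^{1/2}}P'_{\nu},\qquad\Gamma_{\mu}(t):=\Delta_{c}^{-1}(1-S_{\mu}).
\]
If $Z$ is of class $\tau$, where $\tau\in\{\ka-2,\ka-1\}$, then
\begin{equation}\label{eq:invert}
\|\la(1-\Pi)\Gamma_{\mu}Z\|_{(\tau+2)}\lesssim\mu^{-\veps}\log\mu.
\end{equation}
Indeed, the frequencies $\nu>\La$ contribute only if $\mu\gtrsim\La$. In the variable $y=\La x'$, that part of $\la\Gamma_{\mu}$ is a multiplier with a smooth symbol of order $-2$. Its kernel decays rapidly, so the bounds for $Z$ with $r=\La^{-1}$ suffice. There remain $O(\log\mu)$ values of $\nu$, with $\mu^{1/2}<\nu\lesssim\min(\mu,\La)$. For these, the bounds with $r=\nu^{-1}$ give
\[
|\nabla'^{j}\Delta_{c}^{-1}P'_{\nu}Z(x')|\lesssim\nu^{j-2}\mu^{-\veps}\qquad(|x'|\leq\La^{-1},\ j\geq0).
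\]
So all $y$-derivatives of $\la\Delta_{c}^{-1}P'_{\nu}Z$ of order at least two are $O(\mu^{-\veps})$ on $B$. As $1-\Pi$ annihilates affine functions, this proves \eqref{eq:invert}. The same proof applies with $\partial_{t}\Gamma_{\mu}$ in place of $\Gamma_{\mu}$.

Next, we have $|W_{\mu}|\lesssim\mu^{-1-\sigma}$ and $|H_{\mu}|\lesssim\mu^{-\sigma}$. By Bernstein's inequality,
\begin{equation}\label{eq:smoothpart}
\|\la(1-\Pi)S_{\mu}W_{\mu}\|_{(\ka)}+\|S_{\mu}H_{\mu}\|_{(\ka)}\lesssim\mu^{-\sigma}.
\end{equation}

\subsubsection*{Conclusion}
For $\mu\leq\mu_{0}$, both $\|\la(1-\Pi)W_{\mu}\|_{(\ka)}$ and $\|H_{\mu}\|_{(\ka)}$ are $O_{\mu_{0}}(1)$, again by Bernstein's inequality. For $\mu>\mu_{0}$, \eqref{eq:key} gives
\[
W_{\mu}=\partial_{t}(\Gamma_{\mu}H_{\mu})-(\partial_{t}\Gamma_{\mu})H_{\mu}+\Gamma_{\mu}\mathcal{R}_{\mu}+S_{\mu}W_{\mu}.
\]
Now set
\[
\Psi:=(1-\Pi)\sum_{\mu_{0}<\mu\leq\la/16}\Gamma_{\mu}H_{\mu},\qquad\psi:=\theta[\Psi].
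\]
By \eqref{eq:invert}, both $\Psi$ and $\psi$ satisfy \eqref{eq:psi1}. By \eqref{eq:invert} and \eqref{eq:smoothpart},
\[
k=\overline{\nabla'k}\cdot x'+\partial_{t}\Psi+\mathcal{E},\qquad\|\la\mathcal{E}\|_{(\ka)}\lesssim_{\mu_{0}}1.
\]
Applying $\theta$ and using \eqref{eq:ray}, we obtain $\beta-\theta[k]=\dot\theta[\Psi]-\theta[\mathcal{E}]$. This is the first bound in \eqref{eq:psi2}. The second one follows from \eqref{eq:smoothpart}, since $\Delta_{c}\Psi=\sum_{\mu_{0}<\mu\leq\la/16}(1-S_{\mu})H_{\mu}$. For the final statement, use \eqref{eq:k}.
\end{proof}

\section{Proof of the linear estimate}\label{sec:proof}

In this section we prove Theorem \ref{thm:linear}. We may take $t'=0$, and by interpolation it suffices to consider $q=2$ and $q=\infty$.

\subsection{The case $q=2$}

By Lemma \ref{lem:source}, $\F_{\la}v$ is an interaction term, so that $\|\F_{\la}v\|_{L^{2}}\lesssim\sum_{\nu\gtrsim\la}\|\D v_{\nu}\|_{L^{2}}$. For large $\la$, the energy inequality for the Lipschitz metric $g_{\ll\la}$ gives
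\[
\|\D v_{\la}(t)\|_{L^{2}}\leq C_{0}\|\D v_{\la}(0)\|_{L^{2}}+C\int_{0}^{t}\sum_{\nu\gtrsim\la}\|\D v_{\nu}(t')\|_{L^{2}}\ud t'.
\]
For the remaining $\la$, this follows by integrating $\partial_{t}\D v_{\la}$. Multiply by $\la^{\rho+n/2}$, take the $\ell^{2}$ norm, and choose $T$ small.

\subsection{The case $q=\infty$}

We retain the normalization \eqref{eq:vnorm} and the notation from Section \ref{sec:discs}. For $\vartheta\in[0,1]$ set
\[
\jmath_{\vartheta}:=\iota+\vartheta\psi N,\qquad\jmath:=\jmath_{1},\qquad V:=\La^{-d}\la^{-\rho}.
\]
Call a function $Z(t,x')$ \emph{negligible} if
\[
\Big|\int_{0}^{t_{0}}\overline{Z}\ud t\Big|\lesssim_{\mu_{0}}(T+\La^{-1})V.
\]
Our aim is to show that $\partial_{t}((\Lb v_{\la})\circ\jmath)$ is negligible.

\subsubsection*{Estimates on the deformed discs}
Let $K$ be a Schwartz function with $\widehat K=1$ on a sufficiently large ball. If $f$ has Fourier support in $|\xi|\lesssim\la$, then
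\begin{equation}\label{eq:reproduce}
f(x+b/\la)=\int_{\Rn}K(z+b)f(x-z/\la)\ud z\qquad(b\in\Rn).
\end{equation}
If $b$ is a function which is bounded in $H^{\ka}(B)$, or in $\A$, then the corresponding norm of $K(z+b)$ decays rapidly in $z$. Taking $b=\vartheta\la\psi N$ and using \eqref{eq:traceneg}, we obtain
\begin{equation}\label{eq:typeone}
\big|\overline{m\,(f\circ\jmath_{\vartheta})}\big|\lesssim\La^{-d}\|m\|_{(\ka)}|f|_{\infty}\qquad\text{for $f$ of frequency }\la.
\end{equation}
This remains true if $\chi$ is replaced by one of its derivatives in the average.

Next, we claim that the functions
\begin{equation}\label{eq:typetwo}
(\F_{\la}v)\circ\jmath\qquad\text{and}\qquad m\,(\partial g_{\ll\la}\circ\jmath_{\vartheta})(f\circ\jmath)
\end{equation}
are negligible, if $\|m(t,y/\La)\|_{\A}\lesssim_{\mu_{0}}1$ and if $f$ is a component of $\partial v_{\la}$ or of $\la^{-1}\nabla\partial v_{\la}$.

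To prove this, divide $[0,t_{0}]$ into at most $T\La+1$ intervals $I$ of length at most $\La^{-1}$. Given $t_{1}\in I$, let $\iota_{0}$ be the plane \eqref{eq:plane} formed from $\gamma$, $h$, $L$ and the $e_{i}$ at time $t_{1}$. On $I$ we have $\jmath_{\vartheta}=\iota_{0}+b/\la$, where
\[
b=\la\big(\gamma(t)-\gamma(t_{1})-(t-t_{1})\dot\gamma(t_{1})\big)+\big(\La(\eta(t)-\eta(t_{1}))\cdot y+\vartheta\la\psi\big)N.
\]
Since $\ddot\gamma$ and $\dot\eta$ are bounded, Proposition \ref{prop:psi} gives $\|b\|_{\A}\lesssim_{\mu_{0}}1$. Thus \eqref{eq:reproduce} replaces each factor in \eqref{eq:typetwo} by a rapidly convergent superposition of its translates, restricted to $\iota_{0}$ and with coefficients in $\A$.

Recall that $\F_{\la}v$ is an interaction term. Its factor $\Phi_{\ll\la'}$ is bounded in $\A$ on each translate of $\iota_{0}$. Indeed, $\Phi(u)-\Phi(0)\in X^{1+\sigma}_{p}$ and $\partial(\Phi(u))\in X^{\sigma}_{p}$, by Lemma \ref{lem:moser}. Therefore \eqref{eq:tracej} gives $\|\Phi_{\ll\la'}\|_{1/\La,\ka+1}\lesssim1$ and $\|\partial\Phi_{\ll\la'}\|_{1/\La,\ka}\lesssim\La$. So Proposition \ref{prop:bilinear} applies to both functions in \eqref{eq:typetwo}. After summation over the relevant pairs, each interval contributes $O_{\mu_{0}}(\La^{-1}V)$. This proves the claim.

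\subsubsection*{The transport identity}
For vectors $Y$ and $Z$ depending on $(t,x')$, abbreviate
\[
v_{Y}:=Y^{\alpha}(\partial_{\alpha}v_{\la})\circ\jmath,\qquad v_{YZ}:=Y^{\alpha}Z^{\alpha'}(\partial_{\alpha}\partial_{\alpha'}v_{\la})\circ\jmath.
\]
Note that $\partial_{t}\jmath=L+\beta N$ and $\partial_{i}\jmath=e_{i}+(\partial_{i}\psi)N$. Hence
\[
\partial_{t}v_{\Lb}=v_{L\Lb}+\beta v_{N\Lb}+v_{\dot\Lb}.
\]
We eliminate $v_{L\Lb}$ by means of \eqref{eq:frame} and the definition of $\F_{\la}v$. The result is
\begin{align*}
\partial_{t}v_{\Lb}={}&v_{\dot\Lb}+(\beta-\theta[k])v_{N\Lb}-(\F_{\la}v)\circ\jmath+(g_{\ll\la}\circ\jmath-g_{\ll\la}\circ\iota)\cdot(\partial^{2}v_{\la})\circ\jmath\\
&+c^{ij}v_{e_{i}e_{j}}+\tilde k\cdot(\partial^{2}v_{\la})\circ\jmath,
\end{align*}
where $\tilde k:=k+\theta[k]\,N\odot\Lb$. We show that all six terms are negligible.

For the first two this follows from \eqref{eq:typeone} and \eqref{eq:psi2}, and the third appears in \eqref{eq:typetwo}. The fourth does not involve $\partial_{t}^{2}v_{\la}$, and
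\[
g_{\ll\la}\circ\jmath-g_{\ll\la}\circ\iota=\la^{-1}\int_{0}^{1}\la\psi\,(Ng_{\ll\la})\circ\jmath_{\vartheta}\ud\vartheta.
\]
So it is an average of terms as in \eqref{eq:typetwo}, with $m=\la\psi$.

For the fifth term, the chain rule gives
\[
c^{ij}v_{e_{i}e_{j}}=\Delta_{c}(v_{\la}\circ\jmath)-2\partial_{i}(c^{ij}\partial_{j}\psi\,v_{N})+c^{ij}\partial_{i}\psi\,\partial_{j}\psi\,v_{NN}+(\Delta_{c}\psi)v_{N}.
\]
In the first two parts we move the outer derivatives onto $\chi$, at the cost of a factor $\La$ each. Since $|\la v_{\la}|_{\infty}\lesssim\la^{-\rho}$ and $\|\La\nabla'\psi\|_{(\ka)}\lesssim1$, the first three parts are negligible by \eqref{eq:typeone}. By \eqref{eq:psi2} and \eqref{eq:typeone}, the last part differs by a negligible function from $\theta[(\Lb g_{\ll\la})\circ\iota]v_{N}$. This is a sum of terms as in \eqref{eq:typetwo}.

For the sixth term, the definition of $\theta$ ensures that $\tilde k^{\alpha\alpha'}\xi_{\alpha}\xi_{\alpha'}=0$. In other words, $\tilde k$ has no $N\otimes N$ component with respect to the basis $L,e_{1},\dots,e_{d},N$. The sixth term is therefore a sum of expressions $\varkappa\,v_{YZ}$. Here $Y\in\{L,e_{1},\dots,e_{d}\}$, $Z$ is a constant vector, and $\varkappa$ is a linear combination of the entries of $k$, with coefficients that are Lipschitz functions of $t$. Now
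\[
v_{LZ}=\partial_{t}v_{Z}-\beta v_{NZ},\qquad v_{e_{i}Z}=\partial_{i}v_{Z}-(\partial_{i}\psi)v_{NZ}.
\]
The contributions of $v_{NZ}$ are negligible by \eqref{eq:typeone}, because $\varkappa$, $\beta$ and $\nabla'\psi$ are all $O_{\mu_{0}}(\La^{-1})$ in the norm $\|\cdot\|_{(\ka)}$. In $\varkappa\,\partial_{t}v_{Z}$ and $\varkappa\,\partial_{i}v_{Z}$ we integrate by parts. The terms at $t=0$ and $t=t_{0}$ are $O(\La^{-1}V)$. If the derivative lands on $\chi$, on $h$ or on the coefficients in $\varkappa$, then \eqref{eq:typeone} and \eqref{eq:k} apply. If it lands on $g_{\ll\la}\circ\iota$, then we obtain terms as in \eqref{eq:typetwo}. In these, $m$ is a Lipschitz function of $t$, possibly multiplied by $\dot\eta\cdot x'$. Such an $m$ is bounded in $\A$, since $|\ddot\eta|\lesssim\La$.

We have shown that
\begin{equation}\label{eq:transport}
\big|\overline{v_{\Lb}}(t_{0})-\overline{v_{\Lb}}(0)\big|\lesssim_{\mu_{0}}(T+\La^{-1})V.
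\end{equation}

\subsubsection*{Return to flat discs}
One has $f\circ\jmath-f\circ\iota=\psi\int_{0}^{1}(Nf)\circ\jmath_{\vartheta}\ud\vartheta$. So, by \eqref{eq:psi1} and \eqref{eq:typeone}, replacing $\jmath$ by $\iota$ in $\overline{v_{\Lb}}$ costs $O(\mu_{0}^{-\veps/2}V)$, with a constant independent of $\mu_{0}$. At time zero, \eqref{eq:traceneg} gives
\[
\big|\overline{(\Lb v_{\la})\circ\iota}\big|\leq C_{0}V\|\D v(0)\|_{X^{\rho}_{\infty}},
\]
because the frame ranges over a compact set determined by $R_{0}$. By \eqref{eq:transport}, at time $t_{0}$ we then have
\[
\big|\overline{(\Lb v_{\la})\circ\iota}\big|\leq V\mathcal{K},\qquad\mathcal{K}:=C_{0}\|\D v(0)\|_{X^{\rho}_{\infty}}+C\mu_{0}^{-\veps/2}+C_{\mu_{0}}(T+\La^{-1}).
\]
The other choice of $L$ in \eqref{eq:ray} leads to the same disc and the same $h$ at time $t_{0}$, with $L$ and $\Lb$ interchanged. Hence this bound also holds for $Lv_{\la}$. The averages of $v_{\la}$ and $e_{i}v_{\la}$ over the disc are $O(\La^{-1}V)$, by \eqref{eq:traceneg} and an integration by parts.

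The vectors $L,\Lb,e_{1},\dots,e_{d}$ form a basis, with bounds depending only on $R_{0}$. Moreover, $t_{0}$ and the disc were arbitrary. So \eqref{eq:discs} implies that
\[
\la^{\rho}|\D v_{\la}(t)|_{\infty}\leq C_{0}\mathcal{K}\qquad(0\leq t\leq T,\ \La\geq\mu_{0}).
\]
For every $\la$, \eqref{eq:half} and Lemma \ref{lem:moser} also give $|\partial_{t}\D v_{\la}|_{\infty}\lesssim\la^{1-\rho}$, and therefore
\[
\la^{\rho}|\D v_{\la}(t)|_{\infty}\leq C_{0}\|\D v(0)\|_{X^{\rho}_{\infty}}+C\la T.
\]
Use the first estimate for $\la\geq\la_{0}$ and the second for $\la<\la_{0}$, where $\la_{0}\geq\mu_{0}^{2}$. By \eqref{eq:vnorm},
\[
1\leq C_{0}\|\D v(0)\|_{X^{\rho}_{\infty}}+C\mu_{0}^{-\veps/2}+C_{\mu_{0}}(T+\la_{0}^{-1/2})+C\la_{0}T.
\]
Choose first $\mu_{0}$ large, then $\la_{0}$ large, and finally $T_{0}$ small, so that the last three terms sum to at most $\frac12$. Then $1\leq2C_{0}\|\D v(0)\|_{X^{\rho}_{\infty}}$, which completes the proof of Theorem \ref{thm:linear}. \qed

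\begin{thebibliography}{99}

\bibitem{AIT} A.~Ai, M.~Ifrim and D.~Tataru, \emph{The time-like minimal surface equation in Minkowski space: low regularity solutions}, Invent. Math. 235 (2024).

\bibitem{BC} H.~Bahouri and J.-Y.~Chemin, \emph{\'Equations d'ondes quasilin\'eaires et estimations de Strichartz}, Amer. J. Math. 121 (1999).

\bibitem{Bony} J.-M.~Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{Brenner} P.~Brenner, \emph{The Cauchy problem for symmetric hyperbolic systems in $L_{p}$}, Math. Scand. 19 (1966).

\bibitem{FP} D.~Frey and P.~Portal, \emph{$L^{p}$ estimates for wave equations with specific $C^{0,1}$ coefficients}, arXiv:2010.08326.

\bibitem{Grunrock} A.~Gr\"unrock, \emph{On the wave equation with quadratic nonlinearities in three space dimensions}, J. Hyperbolic Differ. Equ. 8 (2011).

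\bibitem{HPR} A.~Hassell, P.~Portal and J.~Rozendaal, \emph{Off-singularity bounds and Hardy spaces for Fourier integral operators}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{HR} A.~Hassell and J.~Rozendaal, \emph{$L^{p}$ and $\HT^{p}_{FIO}$ regularity for wave equations with rough coefficients}, Pure Appl. Anal. 5 (2023).

\bibitem{Hormander} L.~H\"ormander, \emph{Lectures on nonlinear hyperbolic differential equations}, Springer, 1997.

\bibitem{HKM} T.~Hughes, T.~Kato and J.~Marsden, \emph{Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity}, Arch. Rational Mech. Anal. 63 (1977).

\bibitem{KR} S.~Klainerman and I.~Rodnianski, \emph{Improved local well-posedness for quasilinear wave equations in dimension three}, Duke Math. J. 117 (2003).

\bibitem{Lindblad} H.~Lindblad, \emph{Counterexamples to local existence for quasilinear wave equations}, Math. Res. Lett. 5 (1998).

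\bibitem{LRS} N.~Liu, J.~Rozendaal and L.~Song, \emph{$\HT^{1}$ and bmo regularity for wave equations with rough coefficients}, preprint, 2025.

\bibitem{Meyer} Y.~Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M.~Bony}, Rend. Circ. Mat. Palermo, Suppl. 1 (1981).

\bibitem{Miyachi} A.~Miyachi, \emph{On some estimates for the wave equation in $L^{p}$ and $H^{p}$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 27 (1980).

\bibitem{Peral} J.~Peral, \emph{$L^{p}$ estimates for the wave equation}, J. Funct. Anal. 36 (1980).

\bibitem{Rauch} J.~Rauch, \emph{BV estimates fail for most quasilinear hyperbolic systems in dimensions greater than one}, Comm. Math. Phys. 106 (1986).

\bibitem{RT} I.~Rodnianski and T.~Tao, \emph{Global regularity for the Maxwell--Klein--Gordon equation with small critical Sobolev norm in high dimensions}, Comm. Math. Phys. 251 (2004).

\bibitem{Roz} J.~Rozendaal, \emph{Local smoothing and Hardy spaces for Fourier integral operators}, J. Funct. Anal. 283 (2022).

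\bibitem{RS23} J.~Rozendaal and R.~Schippa, \emph{Nonlinear wave equations with slowly decaying initial data}, J. Differential Equations 350 (2023).

\bibitem{RS26} J.~Rozendaal and R.~Schippa, \emph{Local smoothing for rough wave equations}, arXiv:2608.01440.

\bibitem{SSS} A.~Seeger, C.~Sogge and E.~Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. 134 (1991).

\bibitem{SmithH} H.~Smith, \emph{A Hardy space for Fourier integral operators}, J. Geom. Anal. 8 (1998).

\bibitem{ST} H.~Smith and D.~Tataru, \emph{Sharp local well-posedness results for the nonlinear wave equation}, Ann. of Math. 162 (2005).

\bibitem{Tataru} D.~Tataru, \emph{Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III}, J. Amer. Math. Soc. 15 (2002).

\end{thebibliography}

\end{document}
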